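\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Iw}{\mathcal{I}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}

\title[On the restriction of modulo $p$ representations]{On the restriction of irreducible admissible modulo $p$ representations of a $p$-adic reductive group to a minimal parabolic subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the composition factors of the restriction of an irreducible admissible modulo $p$ representation of a $p$-adic reductive group to a minimal parabolic subgroup.
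In particular, a supersingular representation stays irreducible, and every irreducible admissible representation is determined by its restriction.
This extends theorems of Berger and Pa\v{s}k\=unas from $\GL_2$ to groups of any rank.
\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a non-archimedean local field of residue characteristic $p$, $G$ the group of $F$-points of a connected reductive group and $B\subset G$ a minimal parabolic subgroup.
The subject of this paper is the following problem: describe the restriction to $B$ of an irreducible admissible modulo $p$ representation of $G$, and decide whether the restriction determines the representation.
The problem comes from the Langlands correspondence for $\GL_2(\Q_p)$.
The functor of Colmez~\cite{Col}, like its generalization by Schneider-Vign\'eras~\cite{SV}, sees only the action of $B$.

Berger~\cite{Ber} solved the problem for $\GL_2(\Q_p)$ by means of $(\varphi,\Gamma)$-modules.
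Pa\v{s}k\=unas~\cite{Pas} solved it for $\GL_2(F)$, assuming only a central character in place of admissibility.
He proved that a supersingular representation is irreducible under $B$, and that a $B$-homomorphism from it to a smooth representation of $G$ is always $G$-equivariant.
The same holds for the unramified group $\mathrm{U}(2,1)$ with $p$ odd, by Xu~\cite{Xu}.
Das~\cite{Das} treated $\mathrm{SL}_2(F)$, and Abdellatif-Hauseux have announced results in semisimple rank one (see the introduction of~\cite{Xu}).
In higher rank, Vign\'eras~\cite{Vig08} decomposed the restriction of a principal series representation of a split group.
To our knowledge, the supersingular case was open already for $\GL_3(\Q_p)$.
We solve the problem for every $G$ and every $F$.

Fix an algebraically closed field $\kappa$ of characteristic $p$.
Apart from the Banach space representations, representations are smooth and have coefficients in $\kappa$.
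The word \emph{supersingular} includes irreducible and admissible.
Our first result is the following.

\begin{thm}[Theorem~\ref{thm:ss}]\label{intro:ss}
Let $\pi$ be a supersingular representation of $G$.
Then $\pi|_B$ is irreducible, and $\Hom_B(\pi,\pi') = \Hom_G(\pi,\pi')$ for every representation $\pi'$ of $G$.
\end{thm}

The other irreducible admissible representations were classified by Herzig~\cite{Her} for $\GL_n$, by Abe~\cite{Abe} for split groups and by Abe-Henniart-Herzig-Vign\'eras~\cite{AHHV} in general.
They are the representations $I(\Lambda)$, where $\Lambda = (\Pi_1,\Pi_2,\sigma)$ runs through a set $\mathcal{P}$ of triples of the following form.
\begin{itemize}
\item $\Pi_1$ is a subset of the set $\Pi$ of simple roots.
\item $\sigma$ is a supersingular representation of the Levi subgroup $M_{\Pi_1}$.
\item $\Pi_2$ is a subset of a certain set $\Pi_\sigma\subset\Pi\setminus\Pi_1$.
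\end{itemize}
The definitions are recalled in subsection~\ref{subsec:classification}.
Let $W$ be the Weyl group and put
\[
	W(\Lambda) = \bigl\{w\in W\bigm| \{\alpha\in\Pi_1\cup\Pi_\sigma\mid w^{-1}(\alpha)<0\} = \Pi_2\bigr\}.
\]
For $w\in W(\Lambda)$, let $X_w(\sigma)$ be the compact induction from $B\cap w^{-1}\overline{P}_{\Pi_1}w$ to $B$ of the conjugate of $\sigma$ by $w$.

\begin{thm}[Theorem~\ref{thm:main}]
The restriction $I(\Lambda)|_B$ has length $\#W(\Lambda)$ and an irreducible socle.
Its composition factors are the $X_w(\sigma)$ for $w\in W(\Lambda)$, and they are pairwise non-isomorphic.
If $\Lambda\ne\Lambda'$, then $I(\Lambda)|_B$ and $I(\Lambda')|_B$ have no composition factor in common.
\end{thm}

\begin{thm}[Theorem~\ref{thm:hom}, Corollary~\ref{cor:ff}]
Let $\pi'$ be a representation of $G$ which contains no $I(\Pi_1,\Pi_2',\sigma)$ with $\Pi_2'\supsetneq\Pi_2$.
Then $\Hom_B(I(\Lambda),\pi') = \Hom_G(I(\Lambda),\pi')$.
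The restriction to $B$ is fully faithful on irreducible admissible representations.
\end{thm}

Some condition on $\pi'$ is needed, because the Steinberg representation of $\GL_2(F)$ embeds $B$-equivariantly into $\Ind_B^G\mathbf{1}$~\cite{Pas}.
There is also a consequence in characteristic zero.

\begin{thm}[Theorem~\ref{thm:Banach}]
Let $V_1,V_2$ be topologically irreducible unitary Banach space representations of $G$ whose reductions have finite length and admissible composition factors.
Then every $B$-equivariant topological isomorphism $V_1\to V_2$ is $G$-equivariant.
\end{thm}

Our method resembles the proof of the irreducibility of $I(\Lambda)$ in \cite{Her,Abe}.
There one takes a weight in an arbitrary subrepresentation and changes it, one simple root at a time, until one reaches a weight which generates the whole representation.
One of the two operators which change the weight in \cite[Section~4.1]{Abe} is a sum of elements of a Borel subgroup.
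We apply a similar operator in a subspace which is stable only under $B$.
Two things are then needed.
\begin{enumerate}
\item A way to continue when the operator kills the vector. For a supersingular representation this always happens eventually.
\item A class of vectors which generate the same space under $B$ and under $G$.
\end{enumerate}
For (1), we factor the operator into pieces, one for each wall in the apartment.
When a piece kills the vector, we cross the wall by a rank one identity taken from~\cite[Section~3]{Pas}.
In a supersingular representation the weight can change only finitely often, so the process ends at a common eigenvector of the Hecke operators of all affine simple reflections.
These eigenvectors answer (2).
For a general $I(\Lambda)$ we combine this with the Bruhat filtration.
As in \cite[Section~4.2]{Abe}, the answer is governed by descent sets in $W$.

The paper is arranged as follows.
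Section~\ref{sec:prelim} collects known facts.
In Section~\ref{sec:weight} we change the weight and prove Theorem~\ref{intro:ss}.
In Section~\ref{sec:cells} we show that the representations of $B$ attached to Bruhat cells are irreducible and distinct, and we find those which embed into a representation of $G$.
The remaining theorems are deduced in Section~\ref{sec:restriction}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
An algebraic group over $F$ is identified with its group of $F$-points.
Let $S\subset B$ be a maximal split torus, $Z$ its centralizer and $\Nor$ its normalizer, so that $W = \Nor/Z$.
Write $B = ZU$, and let $\overline{B} = Z\overline{U}$ be the opposite subgroup.
Let $\Delta\supset\Delta^+\supset\Pi$ be the sets of reduced roots, of positive reduced roots and of simple roots.
The root subgroup of $\gamma\in\Delta$ is $U_\gamma$; it contains $U_{2\gamma}$ if $2\gamma$ is a root.

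A subset $\Theta\subset\Pi$ gives opposite parabolic subgroups $P_\Theta = M_\Theta N_\Theta\supset B$ and $\overline{P}_\Theta = M_\Theta\overline{N}_\Theta$.
It also gives a root system $\Delta_\Theta$ and a Weyl group $W_\Theta$ with longest element $w_\Theta$.
Let $M'_\Theta$ be the group generated by the $U_\gamma$ for $\gamma\in\Delta_\Theta$.
Then $M_\Theta = ZM_\Theta'$.
For an irreducible component $\Psi$ of $\Delta$, the group $G'_\Psi = M'_{\Pi\cap\Psi}$ is normal in $G$.

Groups act on induced representations by right translation.
For vectors $x,x'$, we write $x\sim x'$ if $\kappa x = \kappa x'$.
We freely use that a nonzero representation of a pro-$p$ group has a nonzero fixed vector.

\subsection{Alcoves and Hecke operators}
For the facts in this subsection, see \cite{BT} and \cite[Sections~2--4]{Vig16}.
The apartment of $S$ in the reduced building is an affine space under the dual $\mathfrak{a}$ of $\R\Delta$.
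An element $z\in Z$ acts on it as the translation by a vector $\nu(z)$, where $\gamma(\nu(z)) = -\mathrm{val}(\gamma(z))$ for $z\in S$.
We call $z$ \emph{strictly dominant} if $\gamma(\nu(z))>0$ for all $\gamma\in\Delta^+$.
Each wall is parallel to the kernel of a unique $\gamma\in\Delta^+$, called its \emph{direction}.
The walls of a given direction are equally spaced.

A \emph{step} $e\colon c\to c'$ is a pair of adjacent alcoves such that the direction $\gamma$ of their common wall increases from $c$ to $c'$.
We also call $\gamma$ the direction of $e$.
A sequence of consecutive steps is an \emph{ascending gallery}.
It crosses no wall twice, so it is minimal.
We write $c\le d$ if there is an ascending gallery from $c$ to $d$.
If $z$ is strictly dominant, then $c\le zc$, and $c\le z^kd$ for large $k$.

Let $Z^0$ be the parahoric subgroup of $Z$ and $Z^1$ its pro-$p$ Sylow subgroup.
The group $Z^0/Z^1$ is finite and abelian.
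For an alcove $c$, let $\Iw(c)$ be its pro-$p$ Iwahori subgroup.
For a unipotent subgroup $H$, put $H(c) = H\cap\Iw(c)$.
The following properties hold.
\begin{enumerate}
\item[(I1)] We have $n\Iw(c)n^{-1} = \Iw(nc)$ for $n\in\Nor$, and $Z^0$ fixes every alcove.
We have $\Iw(c) = U(c)Z^1\overline{U}(c)$.
The groups $U(c)$ and $\overline{U}(c)$ are the products, in any order, of the $U_\gamma(c)$ which they contain.
If $z\in Z$ and $\gamma(\nu(z))>0$, then $U_\gamma(z^kc)$ exhausts $U_\gamma$ as $k\to\infty$ and shrinks to $1$ as $k\to-\infty$.
\item[(I2)] Let $e\colon c\to c'$ be a step of direction $\gamma$.
Then $U_\gamma(c)\subsetneq U_\gamma(c')$, $U_{-\gamma}(c)\supsetneq U_{-\gamma}(c')$, and $U_\beta(c) = U_\beta(c')$ for $\beta\ne\pm\gamma$.
The group generated by $U_\gamma(c')$ and $U_{-\gamma}(c)$ contains an element $n_e\in\Nor$ which acts as the reflection in the common wall.
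The parahoric subgroup $K_e$ of the common face contains $Z^0$, $\Iw(c)$ and $\Iw(c')$, and it normalizes $\Iw(c)\cap\Iw(c')$.
Its Bruhat decomposition can be written as
\[
	K_e = U_\gamma(c')Z^0\Iw(c)\sqcup n_eZ^0\Iw(c).
\]
\item[(I3)] We have $G = U\Nor\Iw(c)$.
\item[(I4)] Let $L\supset Z$ be a Levi subgroup with root system $\Delta_L$.
Its walls correspond to the walls of $G$ whose direction is in $\Delta_L$.
Thus $c$ determines an alcove $c_L$ of $L$, and $\Iw(c)\cap L$ is the pro-$p$ Iwahori subgroup of $c_L$.
\end{enumerate}
Steps for $L$ are always taken with respect to $B\cap L$.

Let $\Nor_\aff$ be the group generated by $Z^0$ and all the $n_e$.
Then $\Nor = Z\Nor_\aff$, and $\nu(Z\cap\Nor_\aff)$ is a lattice in $\mathfrak{a}$.
The affine Weyl group $W_\aff = \Nor_\aff/Z^0$ permutes the alcoves simply transitively.
Fix an alcove $o$, put $\Iw = \Iw(o)$, and choose $n_c\in\Nor_\aff$ with $n_co = c$ for each alcove $c$.
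Let $\Sigma\subset W_\aff$ be the set of reflections in the walls of $o$ and $\ell$ the length function.
The set $\Sigma$ is the disjoint union of subsets $\Sigma_\Psi$ indexed by the components of $\Delta$, and a proper subset of $\Sigma_\Psi$ generates a finite group.
The \emph{type} of a pair of adjacent alcoves $c,c'$ is the image of $n_c^{-1}n_{c'}$ in $W_\aff$.
It belongs to $\Sigma$ and is invariant under $W_\aff$.

Let $\pi$ be a representation of $G$.
For $w\in W_\aff$, fix a lift $n\in\Nor_\aff$ and define $T_w$ on $\pi^\Iw$ by $T_wy = \sum_{g\in\Iw n\Iw/\Iw}gy$.
Let $y\in\pi^\Iw$ be an eigenvector of $Z^0$.
Then $\kappa T_wy$ is stable under $Z^0$ and independent of the lift.
In characteristic $p$, the braid relations and the quadratic relations give
\begin{equation}\label{eq:Hecke}
	T_wT_{w'}y\sim T_{ww'}y\ \text{ if }\ell(ww') = \ell(w)+\ell(w'),\qquad T_sT_sy\in\kappa T_sy\ \text{ for }s\in\Sigma.
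\end{equation}

\subsection{Irreducible admissible representations}\label{subsec:classification}
By \cite{AHHV}, an irreducible admissible representation is supersingular if and only if it is supercuspidal.
This means that it is not a subquotient of the parabolic induction of an irreducible admissible representation of a proper Levi subgroup.

\begin{prop}\label{prop:nilp}
Let $\pi$ be a supersingular representation of $G$.
\begin{enumerate}
\item There is an integer $h$ such that $T_w = 0$ on $\pi^\Iw$ whenever $\ell(w)>h$.
\item For each component $\Psi$ of $\Delta$, the group $G_\Psi'$ acts non-trivially on $\pi$.
\end{enumerate}
\end{prop}
\begin{proof}
(1)
By Ollivier-Vign\'eras~\cite{OV}, $\pi^\Iw$ is a supersingular module over the pro-$p$ Iwahori Hecke algebra.
By Vign\'eras~\cite[Section~6]{Vig17}, a simple supersingular module is a direct sum of characters of the affine subalgebra, and each of these characters vanishes on $T_s$ for at least one $s$ in every $\Sigma_\Psi$.
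So $\pi^\Iw$ has a complete flag, stable under $Z^0$ and all $T_s$, such that on each graded piece the $s$ with $T_s\ne0$ generate a finite group.
Choose $h_0$ larger than the length of every element of these finite groups.
Then $T_w$ kills every graded piece if $\ell(w)\ge h_0$.
Hence it kills $\pi^\Iw$ if $\ell(w)\ge h_0\dim\pi^\Iw$.

(2)
Suppose that $G_\Psi'$ acts trivially, and put $\Theta = \Pi\setminus\Psi$.
We have $G = M_\Theta G_\Psi'$ and $N_\Theta,\overline{N}_\Theta\subset G'_\Psi$.
So $\pi|_{M_\Theta}$ is irreducible, and it is admissible because $\pi^{\Iw\cap M_\Theta} = \pi^\Iw$.
By Frobenius reciprocity, $\pi$ embeds into $\Ind_{P_\Theta}^G(\pi|_{M_\Theta})$.
Thus $\pi$ is not supercuspidal.
\end{proof}

Let $\Pi_1\subset\Pi$, and let $\sigma$ be a supersingular representation of $M_{\Pi_1}$.
Let $\Pi_\sigma$ be the set of $\alpha\in\Pi$ orthogonal to $\Pi_1$ such that $Z\cap M'_{\{\alpha\}}$ acts trivially on $\sigma$.
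Then $\sigma$ has a unique extension to $M_{\Pi_1\cup\Pi_\sigma}$ on which $M'_{\Pi_\sigma}$ acts trivially~\cite[Chapter~II]{AHHV}.
We write $\sigma$ for it too.
Let $\mathcal{P}$ be the set of triples $\Lambda = (\Pi_1,\Pi_2,\sigma)$ with $\Pi_2\subset\Pi_\sigma$, where $\sigma$ is taken up to isomorphism.
Put
\[
	J(\Lambda) = \Ind_{\overline{P}_{\Pi_1\cup\Pi_2}}^G\sigma,\qquad
	I(\Lambda) = J(\Lambda)\Big/\sum_{\alpha\in\Pi_\sigma\setminus\Pi_2}J(\Pi_1,\Pi_2\cup\{\alpha\},\sigma).
\]
We apply the classification with $\overline{B}$ as the standard minimal parabolic subgroup.

\begin{thm}[\cite{Abe,AHHV}]
The map $\Lambda\mapsto I(\Lambda)$ is a bijection from $\mathcal{P}$ onto the set of irreducible admissible representations of $G$ up to isomorphism.
\end{thm}

By descending induction on $\Pi_2$, the kernel of $J(\Lambda)\to I(\Lambda)$ has finite length, and its composition factors have the form $I(\Pi_1,\Pi_2',\sigma)$ with $\Pi_2'\supsetneq\Pi_2$.

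\subsection{The open cell}
Let $P = MN$ be one of the $P_\Theta$.
Fix $z\in S$, central in $M$, with $\alpha(\nu(z))>0$ for $\alpha\in\Pi\setminus\Theta$.
The group $N$ acts on $C_c^\infty(N)$ by right translation, and $M$ acts by conjugation.
For a representation $\rho$ of $M$, the functions in $\Ind_{\overline{P}}^G\rho$ with support in $\overline{P}N$ form the $P$-representation $C_c^\infty(N)\otimes\rho$.
The next lemma is a form of Emerton's adjunction~\cite{Eme} (see also \cite{VigAdj}).
We include a proof, since we need it without admissibility.

\begin{lem}\label{lem:open}
Let $\pi$ be a representation of $G$ and $\lambda\in\kappa^\times$.
\begin{enumerate}
\item There is a representation $R$ of $M$ with the following property.
Let $H$ be $M$ or $B\cap M$, and let $\rho$ be a representation of $H$ on which $z$ acts by $\lambda$.
Then $\Hom_{HN}(C_c^\infty(N)\otimes\rho,\pi) = \Hom_H(\rho,R)$, compatibly with restriction from $M$ to $B\cap M$.
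\item Let $\rho$ be a representation of $M$ on which $z$ acts by $\lambda$.
Then the restriction map $\Hom_G(\Ind_{\overline{P}}^G\rho,\pi)\to\Hom_P(C_c^\infty(N)\otimes\rho,\pi)$ is bijective.
\end{enumerate}
\end{lem}
\begin{proof}
Put $N_k = N(z^{-k}o)$.
These groups decrease to $1$.

(1)
The group $M$ acts on $\Hom_N(C_c^\infty(N),\pi)$ by conjugation.
Let $R$ be the $\lambda$-eigenspace of $z$.
The function $1_{N_0}$ generates $C_c^\infty(N)$ under $N$ and $z^{\pm1}$, so $\psi\in R$ is determined by $\psi(1_{N_0})$.
Hence $\psi$ is fixed by an open subgroup of $M$ which normalizes $N_0$ and fixes $\psi(1_{N_0})$.
Thus $R$ is smooth.
The formula is the usual adjunction between $\otimes$ and $\Hom$.

(2)
Put $\mathcal{C} = C_c^\infty(N)\otimes\rho$, and let $\phi\colon\mathcal{C}\to\pi$ be $P$-equivariant.
We claim that $\phi(gf) = g\phi(f)$ if $g\in G$ and $f,gf\in\mathcal{C}$.
Take $n\in N$ with $v = f(n)\ne0$, and put $f_k = 1_{N_k}\otimes v = \lambda^kz^{-k}f_0$.
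For large $k$, the function $f$ agrees with $n^{-1}f_k$ on $N_kn$.
Since $ng^{-1}$ lies in the support of $gf$, we can write $gn^{-1} = a\bar{n}$ with $a\in P$ and $\bar{n}\in\overline{N}$.
For large $k$, the element $z^k\bar{n}z^{-k}$ fixes $f_0$ and $\phi(f_0)$, so $\bar{n}$ fixes $f_k$ and $\phi(f_k)$.
Then
\[
	\phi(gn^{-1}f_k) = a\phi(f_k) = a\bar{n}\phi(f_k) = g\phi(n^{-1}f_k).
\]
Two sets of the form $N_kn$ are nested or disjoint.
By compactness, $f$ is a finite sum of functions $n^{-1}f_k$ as above, and the claim follows.

If $f\in\Ind_{\overline{P}}^G\rho$ and $gf\in\mathcal{C}$ for some $g$, put $\Phi(f) = g^{-1}\phi(gf)$.
By the claim, this is independent of $g$.
For a general $f$, cut $\overline{P}\backslash G$ into compact open sets, each lying in a translate of the open cell, and add the values of $\Phi$ on the pieces of $f$.
A common refinement shows that the sum is independent of the partition.
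So $\Phi$ is a $G$-equivariant extension of $\phi$.
It is unique because $\mathcal{C}$ generates $\Ind_{\overline{P}}^G\rho$.
\end{proof}

\section{Changing the weight in a $B$-stable subspace}\label{sec:weight}
\subsection{Operators attached to a step}
\begin{defn}
Let $c$ be an alcove.
A \emph{$c$-vector} in a representation of $B$ is a nonzero eigenvector of $Z^0$ which is fixed by $U(c)$.
In a representation of $G$, it is an \emph{Iwahori $c$-vector} if it is also fixed by $\Iw(c)$.
An \emph{affine weight vector} is an Iwahori $o$-vector $y$ such that $T_sy\in\kappa y$ for all $s\in\Sigma$.
\end{defn}

The last name is chosen because the $\Iw$-fixed line of a weight, that is, of an irreducible representation of a special parahoric subgroup, has this property for the reflections $s$ fixing the special vertex.
A $c$-vector is fixed by $Z^1$.
Every nonzero subspace which is stable under $U(c)Z^0$ contains a $c$-vector, since $U(c)Z^1$ is a normal pro-$p$ subgroup with finite abelian quotient.

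Let $e\colon c\to c'$ be a step of direction $\gamma$.
Choose representatives $u_1 = 1,u_2,\dots,u_q$ of $U_\gamma(c')/U_\gamma(c)$.
They also represent $U(c')/U(c)$ and $\Iw(c')/(\Iw(c)\cap\Iw(c'))$, and $p$ divides $q$.
For $i\ge2$ we have $u_i\notin Z^0\Iw(c)$.
By (I2), there is $b_i\in U_\gamma(c')Z^0$ such that $n_eu_i\in b_i\Iw(c)$.
Define two elements of the group algebra $\kappa[U_\gamma(c')Z^0]$ by
\[
	\theta_e = \sum_{i = 1}^qu_i,\qquad\xi_e = -\sum_{i = 2}^qb_i.
\]
For a $c$-vector $x$, put
\[
	e(x) = \begin{cases}\theta_ex & (\theta_ex\ne0),\\ \xi_ex & (\theta_ex = 0).\end{cases}
\]
This definition uses only the action of $B$.

\begin{lem}\label{lem:step}
Let $e\colon c\to c'$ be a step of type $s$ and $x$ an Iwahori $c$-vector.
Put $y = n_c^{-1}x$ and $y' = n_{c'}^{-1}e(x)$.
\begin{enumerate}
\item We have $n_{c'}^{-1}\theta_ex\sim T_sy$.
\item If $T_sy\ne0$, then $y'\sim T_sy$. If $T_sy = 0$, then $y'\sim y$.
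\item The vector $e(x)$ is an Iwahori $c'$-vector, and $T_sy'\in\kappa y'$.
\end{enumerate}
In particular, $y'\sim y$ if $y$ is an affine weight vector.
\end{lem}
\begin{proof}
The element $n = n_{c'}^{-1}n_c$ lifts $s$, and the elements $n_{c'}^{-1}u_in_{c'}$ represent $\Iw/(\Iw\cap n\Iw n^{-1})$.
Since $n_{c'}^{-1}\theta_ex = \sum_i(n_{c'}^{-1}u_in_{c'})ny$, we obtain (1) and the first half of (2).
If $T_sy = 0$, then
\[
	0 = n_e\theta_ex = n_ex+\sum_{i\ge2}b_ix.
\]
So $e(x) = \xi_ex = n_ex$.
As $n_{c'}^{-1}n_en_c\in Z^0$, this gives $y'\sim y$.
Finally, (3) follows from (2) and \eqref{eq:Hecke}.
\end{proof}

The next lemma produces Iwahori vectors.
For $\GL_2$ the argument is in \cite[Section~4]{Pas}.

\begin{lem}\label{lem:level}
Let $c_0\to\dots\to c_r$ be an ascending gallery.
Let $x_i$ be $c_i$-vectors in a representation of $G$ such that $x_{i+1}\in\kappa[U(c_{i+1})Z^0]x_i$ for all $i$.
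If $\overline{U}(c_r)$ fixes $x_0$, then $x_r$ is an Iwahori $c_r$-vector.
\end{lem}
\begin{proof}
Put $H_i = \Iw(c_i)\cap\Iw(c_r) = U(c_i)Z^1\overline{U}(c_r)$.
We show by induction that $H_i$ fixes $x_i$.
This holds for $i = 0$.
We have $H_i = H_{i+1}\cap(\Iw(c_i)\cap\Iw(c_{i+1}))$.
By (I2), both groups on the right are normalized by $U(c_{i+1})Z^0$.
Therefore $H_i$ fixes $x_{i+1}$ if it fixes $x_i$.
Then so does $H_{i+1} = U(c_{i+1})H_i$.
\end{proof}

\subsection{Reaching an affine weight vector}
The following is our version of the theorem of changing the weight.

\begin{thm}\label{thm:change}
Let $\varphi\colon\pi\to\pi_0$ be a homomorphism of representations of $G$ which is injective on a $B$-stable subspace $X$.
Let $x\in X$ be an Iwahori $c$-vector, and let $h\ge0$ be such that $T_w\varphi(n_c^{-1}x) = 0$ whenever $\ell(w)>h$.
Let $z\in Z\cap\Nor_\aff$ be strictly dominant and put $d = z^{h+1}c$.
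Then there is an ascending gallery $e_1,\dots,e_r$ from $c$ to $d$ such that $n_d^{-1}e_r(\dotsm e_1(x))$ is an affine weight vector.
\end{thm}
\begin{proof}
Choose ascending galleries from $z^jc$ to $z^{j+1}c$ for $0\le j\le h$, and call them blocks.
The types in a block form a reduced expression of a translation by a regular vector.
This translation has infinite order in each irreducible factor of $W_\aff$.
Hence every $s\in\Sigma$ occurs as a type in every block.

Join the blocks into one gallery with steps $e_i\colon c_{i-1}\to c_i$ of types $s_i$.
Put $x_0 = x$, $x_i = e_i(x_{i-1})$ and $y_i = n_{c_i}^{-1}x_i$.
By Lemma~\ref{lem:step}, $x_i$ is an Iwahori $c_i$-vector.
It lies in $X$, so $\varphi(y_i)\ne0$.
Say that the weight changes at $i$ if $y_i\not\sim y_{i-1}$.

We claim that $y_i\sim T_{w_i}y_0$ for some $w_i\in W_\aff$ whose length is the number of changes up to $i$.
If there is no change at $i$, take $w_i = w_{i-1}$.
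If there is one, then $y_i\sim T_{s_i}y_{i-1}\notin\kappa y_{i-1}$ by Lemma~\ref{lem:step}.
If we had $\ell(s_iw_{i-1})<\ell(w_{i-1})$, then $y_{i-1}\sim T_{s_i}T_{s_iw_{i-1}}y_0$, and \eqref{eq:Hecke} would give $T_{s_i}y_{i-1}\in\kappa y_{i-1}$.
So $\ell(s_iw_{i-1})>\ell(w_{i-1})$, and we can take $w_i = s_iw_{i-1}$.

Now $T_{w_r}\varphi(y_0)\sim\varphi(y_r)\ne0$, so there are at most $h$ changes.
One of the $h+1$ blocks contains no change.
Along this block the line $\kappa y_i$ is constant, and it is stable under every $T_s$ by Lemma~\ref{lem:step}~(3).
So it is spanned by an affine weight vector.
By Lemma~\ref{lem:step}, the line does not change afterwards.
\end{proof}

\begin{prop}\label{prop:generate}
Let $y$ be an affine weight vector in a representation of $G$.
If a $B$-stable subspace $X$ contains $n_cy$ for one alcove $c$, then it contains the $G$-representation generated by $y$.
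\end{prop}
\begin{proof}
For a step $e\colon c\to c'$, we have $n_{c'}y\sim e(n_cy)\in X$ by Lemma~\ref{lem:step}.
Hence $n_dy\in X$ for all $d\ge c$.
Let $d$ be any alcove, and let $z\in Z\cap\Nor_\aff$ be strictly dominant.
For large $k$ we have $z^kd\ge c$, so $n_dy\sim z^{-k}n_{z^kd}y\in X$.
Thus $X$ contains $\Nor_\aff y$.
By (I3), $Gy = UZ\Nor_\aff y\subset X$.
\end{proof}

\subsection{Supersingular representations}
\begin{thm}\label{thm:ss}
Let $\pi_0$ be a supersingular representation of $G$.
Then $\pi_0$ contains an affine weight vector, and $\pi_0|_B$ is irreducible.
For every representation $\pi'$ of $G$, we have $\Hom_B(\pi_0,\pi') = \Hom_G(\pi_0,\pi')$.
\end{thm}
\begin{proof}
Let $\varphi\colon\pi\to\pi_0$ be a $G$-homomorphism which is injective on a nonzero $B$-stable subspace $X$.
We first show that $X$ contains the $G$-representation generated by an affine weight vector.
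Take an alcove $c_0$ and a $c_0$-vector $x_0\in X$.
By (I1), there is an ascending gallery $c_0\to\dots\to c_r$ such that $\overline{U}(c_r)$ fixes $x_0$.
Choose successively a $c_{i+1}$-vector $x_{i+1}\in\kappa[U(c_{i+1})Z^0]x_i$.
Then $x_r\in X$ is an Iwahori $c_r$-vector by Lemma~\ref{lem:level}.
By Proposition~\ref{prop:nilp}, we can apply Theorem~\ref{thm:change} to it.
So $X$ contains $n_dy$ for an alcove $d$ and an affine weight vector $y$.
By Proposition~\ref{prop:generate}, it contains $Gy$.

Taking for $\varphi$ the identity of $\pi_0$, we obtain the first two assertions.
For the last one, let $X\subset\pi_0\oplus\pi'$ be the graph of a $B$-homomorphism $\phi$, and let $\varphi$ be the first projection.
A nonzero $G$-subrepresentation contained in $X$ projects onto $\pi_0$, so it equals $X$.
Therefore $\phi$ is $G$-equivariant.
\end{proof}

We need one more property of affine weight vectors.
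For such a vector $y$ and $s\in\Sigma$, say that $s$ \emph{kills} $y$ if $T_sy = 0$, and that $s$ \emph{fixes} $y$ if $\Iw(so)$ fixes $y$.
Let $e\colon c\to c'$ be any step of type $s$.
Then $s$ kills $y$ if and only if $\theta_en_cy = 0$.
Since $\Iw(c') = U(c')(\Iw(c)\cap\Iw(c'))$, it fixes $y$ if and only if $U(c')$ fixes $n_cy$.

\begin{lem}\label{lem:sign}
Let $y$ be an affine weight vector such that $T_wy = 0$ for all but finitely many $w\in W_\aff$.
Let $\Psi$ be a component of $\Delta$.
\begin{enumerate}
\item If every element of $\Sigma_\Psi$ fixes $y$, then $G'_\Psi$ acts trivially on the representation generated by $y$.
This does not happen in a supersingular representation.
\item Suppose that some element of $\Sigma_\Psi$ does not fix $y$.
Let $\mu\in\mathfrak{a}$ satisfy the following for every step of direction $\gamma\in\Psi$ and type $s$: if $\gamma(\mu)>0$ then $s$ does not kill $y$, and if $\gamma(\mu)<0$ then $s$ fixes $y$.
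Then $\gamma(\mu) = 0$ for all $\gamma\in\Psi$.
\end{enumerate}
\end{lem}
\begin{proof}
(1)
By (I2), $y$ is fixed by a lift of each $s\in\Sigma_\Psi$.
So it is fixed by $\Iw(wo)$ for all $w$ in the group generated by $\Sigma_\Psi$.
By (I1), it is fixed by $U_\gamma$ for all $\gamma\in\Psi$, hence by the normal subgroup $G_\Psi'$.
The second assertion follows from Proposition~\ref{prop:nilp}~(2).

(2)
Some $s\in\Sigma_\Psi$ kills $y$.
Otherwise $T_wy\ne0$ for all $w$ in the infinite group generated by $\Sigma_\Psi$.
Let $s'\in\Sigma_\Psi$ be an element which does not fix $y$.
The directions of the steps of type $s$ are exactly the positive roots in one $W$-orbit $O\subset\Psi$.
In the same way $s'$ gives an orbit $O'$.
By assumption, $\gamma(\mu)\le0$ on $O\cap\Delta^+$ and $\gamma(\mu)\ge0$ on $O'\cap\Delta^+$.

The endomorphism $\eta\mapsto\sum_{\gamma\in O\cap\Delta^+}\langle\eta,\check{\gamma}\rangle\gamma$ of $\R\Psi$ commutes with $W$ and has positive trace.
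So it is a positive scalar.
Hence each dominant $\eta\in\R\Psi$ is a non-negative combination of $O\cap\Delta^+$, and $\eta(\mu)\le0$.
Using $O'$, we get $\eta(\mu)\ge0$.
The dominant elements span $\R\Psi$, so the lemma follows.
\end{proof}

\section{Representations attached to Bruhat cells}\label{sec:cells}
\subsection{Construction and irreducibility}
Let $Q$ be any parabolic subgroup containing $Z$, and let $L\supset Z$ be its Levi subgroup.
Let $\tau$ be a supersingular representation of $L$, inflated to $Q$.
Put
\[
	X(Q,\tau) = \cInd_{B\cap Q}^B\tau.
\]
Choose $z_Q\in S$, central in $L$, such that $\mu = \nu(z_Q)$ satisfies: $U_\gamma\subset Q$ if and only if $\gamma(\mu)\le0$.
Then $\Delta_L = \{\gamma\in\Delta\mid\gamma(\mu) = 0\}$.
Let $U^\mu$ be the group generated by the $U_\gamma$ with $\gamma\in\Delta^+$ and $\gamma(\mu)>0$.
The multiplication $(B\cap Q)\times U^\mu\to B$ is a homeomorphism.
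So restriction to $U^\mu$ identifies $X(Q,\tau)$ with $C_c^\infty(U^\mu)\otimes\tau$.

The following argument is that of Vign\'eras~\cite{Vig08} for principal series.

\begin{lem}\label{lem:tensor}
Let $\rho$ be a representation of $B\cap L$ on which $z_Q$ acts by a scalar.
Every subrepresentation $Y$ of $\cInd_{B\cap Q}^B\rho$ equals $\cInd_{B\cap Q}^B\rho_0$ for a subrepresentation $\rho_0\subset\rho$.
In particular, $X(Q,\tau)$ is irreducible.
\end{lem}
\begin{proof}
Put $\rho_0 = \{v\in\rho\mid C_c^\infty(U^\mu)\otimes v\subset Y\}$.
The image $\overline{Y}$ of $Y$ in $C_c^\infty(U^\mu)\otimes(\rho/\rho_0)$ is stable under $U^\mu$ and $z_Q^{\pm1}$.
Suppose that it contains $f\ne0$, and take $c$ such that $U^\mu(c)$ contains the support of $f$.
The span of the translates of $f$ under $U^\mu(c)$ has a nonzero fixed vector, which has the form $1_{U^\mu(c)}\otimes\bar{v}$.
The groups $U^\mu(z_Q^{-k}c)$ shrink to $1$, so $C_c^\infty(U^\mu)\otimes\bar{v}\subset\overline{Y}$.
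This contradicts the definition of $\rho_0$.
Hence $Y = C_c^\infty(U^\mu)\otimes\rho_0$, and $\rho_0 = \{f(1)\mid f\in Y\}$ is stable under $B\cap L$.
The last assertion follows from Theorem~\ref{thm:ss} for $L$, since $\tau$ has a central character.
\end{proof}

For $v\in\tau^{U(c)\cap L}$, put $f_{c,v} = 1_{U^\mu(c)}\otimes v$.
These are exactly the $U(c)$-fixed elements of $X(Q,\tau)$ with support in $(B\cap Q)U(c)$.
We have $zf_{c,v} = f_{zc,zv}$ for $z\in Z$.
For a step $e\colon c\to c'$ of direction $\gamma$, the following formulas hold.
\begin{enumerate}
\item[(C1)] If $\gamma(\mu)>0$, then $\theta_ef_{c,v} = f_{c',v}$.
\item[(C2)] If $\gamma(\mu) = 0$, then $bf_{c,v} = f_{c,bv}$ for $b\in U_\gamma(c')Z^0$. If moreover $U_\gamma(c')$ fixes $v$, then $f_{c,v} = f_{c',v}$.
\item[(C3)] If $\gamma(\mu)<0$, then $f_{c,v} = f_{c',v}$. So this vector is fixed by $U(c')$ and killed by $\theta_e$.
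\end{enumerate}
Indeed, in the first case the $u_i$ represent $U^\mu(c')/U^\mu(c)$.
In the other cases $U^\mu(c') = U^\mu(c)$, and $U_\gamma(c')Z^0$ is a subgroup of $B\cap Q$ which normalizes $U(c)$.

Fix an affine weight vector $y_\tau\in\tau$, with respect to the alcove $o_L$.
Let $\Nor_{L,\aff}$ be the analogue of $\Nor_\aff$ for $L$.
For an alcove $c$ of $G$, put
\[
	v_c = n_{c_L}y_\tau,\qquad x_c = f_{c,v_c},
\]
where $n_{c_L}\in\Nor_{L,\aff}$ takes $o_L$ to $c_L$.
Then $x_c$ is a $c$-vector.

\begin{lem}\label{lem:family}
\begin{enumerate}
\item For each step $e\colon c\to c'$, we have $e(x_c)\in\kappa x_{c'}$ and $x_{c'}\in\kappa[U(c')Z^0]x_c$.
\item There is a strictly dominant $t\in Z$ such that $x_{tc}\sim tx_c$ for all $c$.
\end{enumerate}
\end{lem}
\begin{proof}
(1)
Let $\gamma$ be the direction of $e$.
If $\gamma(\mu)\ne0$, then $v_{c'} = v_c$, and we use (C1) or (C3).
If $\gamma(\mu) = 0$, then $c_L\to c'_L$ is a step for $L$.
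By (I4), the same $n_e$, $u_i$ and $b_i$ can be used for it.
Lemma~\ref{lem:step} for $L$ gives $e(v_c)\sim v_{c'}$, and (C2) gives $e(x_c)\sim x_{c'}$.

(2)
We have $v_{tc}\sim tv_c$ for all $c$ if $t\in Z\cap\Nor_{L,\aff}$, and also if $t\in S$ is central in $L$.
The group generated by these elements has an image under $\nu$ which spans $\mathfrak{a}$.
So it contains a strictly dominant element.
\end{proof}

\subsection{Comparison of two cells}
\begin{prop}\label{prop:distinct}
If $X(Q,\tau)\simeq X(Q',\tau')$, then $Q = Q'$ and $\tau\simeq\tau'$.
\end{prop}
\begin{proof}
Let $\phi$ be an isomorphism, and use primes for the objects attached to $(Q',\tau')$.
We claim that, for every alcove $d$, there is $v\ne0$ with $\phi(x_d) = f'_{d,v}$.
By Lemma~\ref{lem:family}~(2), we may replace $d$ with $t^kd$.
So we may assume that $d\ge o$ and that $\phi(x_o)$ has support in $(B\cap Q')U(d)$.
This set is stable under right multiplication by $U(d)Z^0$, and $x_d\in\kappa[U(d)Z^0]x_o$ by Lemma~\ref{lem:family}~(1).
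Hence $\phi(x_d)$ has support in the same set.
It is fixed by $U(d)$, so the claim holds.

Apply (C1) and (C3) in $X(Q',\tau')$.
For a step $e\colon d\to d'$ of direction $\gamma$, we find
\begin{equation}\label{eq:compare}
	\gamma(\mu')>0\implies\theta_ex_d\ne0,\qquad\gamma(\mu')<0\implies\text{$U(d')$ fixes $x_d$}.
\end{equation}
If $\gamma\in\Delta_L$, then (C2) gives the same implications for $v_d$ and $U(d')\cap L$.
Every step for $L$ comes from a step for $G$.
So Proposition~\ref{prop:nilp} and Lemma~\ref{lem:sign}, applied to $y_\tau$ and to each component of $\Delta_L$, show that $\Delta_L$ vanishes on $\mu'$.
By symmetry, $L = L'$.
Comparing \eqref{eq:compare} with (C1) and (C3) for $X(Q,\tau)$, we see that $\gamma(\mu)$ and $\gamma(\mu')$ never have opposite signs.
Hence $Q = Q'$.

Put $z = z_Q$, and let $\lambda$ be the scalar by which it acts on $\tau$.
We have
\[
	zf_{d,v} = \lambda\sum_{u\in U^\mu(zd)/U^\mu(d)}uf_{d,v}.
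\]
Applying this to $x_d$, and its analogue to $\phi(x_d)$, we see that $z$ acts on $\tau'$ by $\lambda$ too.
By Lemma~\ref{lem:tensor}, the graph of $\phi$ is induced from a $(B\cap L)$-subrepresentation of $\tau\oplus\tau'$.
This subrepresentation is the graph of a $(B\cap L)$-isomorphism $\tau\to\tau'$, which is $L$-equivariant by Theorem~\ref{thm:ss}.
\end{proof}

\subsection{Cells contained in a representation of $G$}
For $\Lambda = (\Pi_1,\Pi_2,\sigma)\in\mathcal{P}$, let
\[
	X(\Lambda) = C_c^\infty(N_{\Pi_1\cup\Pi_2})\otimes\sigma\subset J(\Lambda)
\]
be the space of functions supported in the open cell.

\begin{prop}\label{prop:envelope}
For every representation $\pi$ of $G$, the restriction map $\Hom_G(J(\Lambda),\pi)\to\Hom_B(X(\Lambda),\pi)$ is bijective.
\end{prop}
\begin{proof}
Put $M = M_{\Pi_1\cup\Pi_2} = M_{\Pi_1}M'_{\Pi_2}$.
By Lemma~\ref{lem:open}, it suffices to show that a $(B\cap M)$-homomorphism $\psi$ from $\sigma$ to a representation of $M$ is $M$-equivariant.
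It is $M_{\Pi_1}$-equivariant by Theorem~\ref{thm:ss}.
The group $B\cap M'_{\Pi_2}$ acts trivially on $\psi(\sigma)$.
It contains $U\cap M_{\Pi_2}$, and also an element $z\in Z$ with $\alpha(\nu(z))>0$ for $\alpha\in\Pi_2$.
For $\bar{u}\in\overline{U}\cap M_{\Pi_2}$, the elements $z^k\bar{u}z^{-k}$ tend to $1$.
By smoothness, $\bar{u}$ acts trivially on $\psi(\sigma)$.
So $M'_{\Pi_2}$ acts trivially on $\psi(\sigma)$, as it does on $\sigma$.
\end{proof}

No other cell can be a subrepresentation.

\begin{thm}\label{thm:embed}
If $X(Q,\tau)$ embeds $B$-equivariantly into a representation $\pi$ of $G$, then $X(Q,\tau)\simeq X(\Lambda)$ for some $\Lambda\in\mathcal{P}$.
\end{thm}

The proof occupies the rest of this section.
It is enough to find $\Pi_1,\Pi_2\subset\Pi$ such that
\begin{equation}\label{eq:goal}
	L = M_{\Pi_1},\qquad\{\gamma\in\Delta^+\mid\gamma(\mu)<0\} = \Delta_{\Pi_2}\cap\Delta^+,\qquad\Pi_2\subset\Pi_\tau.
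\end{equation}
Indeed, we then have $B\cap Q = B\cap M_{\Pi_1\cup\Pi_2}$ and $X(Q,\tau) = X(\Pi_1,\Pi_2,\tau)$.

We begin with a reduction.
Let $\Theta\subset\Pi$ be the smallest subset such that $\Delta_\Theta$ contains every $\gamma\in\Delta^+$ with $\gamma(\mu)\le0$.
Put $M = M_\Theta$.
Then $L$ and $B\cap Q$ lie in $M$, and induction in stages gives
\[
	X(Q,\tau) = C_c^\infty(N_\Theta)\otimes X^M,\qquad X^M = \cInd_{B\cap Q}^{B\cap M}\tau.
\]
Here $X^M$ is the irreducible representation attached to $(Q\cap M,\tau)$ for the group $M$, and the center of $M$ acts on it by scalars.
By Lemma~\ref{lem:open}~(1), $X^M$ embeds into a representation of $M$.
Since \eqref{eq:goal} for $M$ implies \eqref{eq:goal} for $G$, we may replace $G$ with $M$.
From now on we assume that $X(Q,\tau)\subset\pi$ and that
\begin{equation}\label{eq:full}
	\text{every simple root occurs in some $\gamma\in\Delta^+$ with $\gamma(\mu)\le0$.}
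\end{equation}

By Lemmas~\ref{lem:level} and~\ref{lem:family}~(1), $x_d$ is an Iwahori $d$-vector if $d\ge o$ and $\overline{U}(d)$ fixes $x_o$.
By Lemma~\ref{lem:family}~(2), the same is then true for every $d$.
So $e(x_c)\ne0$ by Lemma~\ref{lem:step}, and $e(x_c)\sim x_{c'}$ for each step $e\colon c\to c'$.
Put $y_c = n_c^{-1}x_c$.
If $e$ has type $s$, Lemma~\ref{lem:step} gives
\begin{equation}\label{eq:action}
	T_sy_c\in\kappa y_{c'},\qquad T_sy_{c'}\in\kappa y_{c'}.
\end{equation}
Call $e$ \emph{null} if $\theta_ex_c = 0$, or equivalently if $T_sy_c = 0$.

\begin{lem}\label{lem:null}
There is an integer $r$ such that every ascending gallery with $r$ steps contains a null step.
\end{lem}
\begin{proof}
Consider an ascending gallery from $c$ to $d$ without null steps.
By (C3), it has no step with $\gamma(\mu)<0$.
The steps with $\gamma(\mu) = 0$ give an ascending gallery for $L$.
Its types form a reduced word, and none of them kills $y_\tau$ by (C2).
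By Proposition~\ref{prop:nilp} for $\tau$, the number of these steps is bounded.

Let $a\in\mathfrak{a}$ be the vector from a point of $c$ to a point of $d$.
We have shown that $\gamma(a)$ is bounded above for $\gamma\in\Delta^+$ with $\gamma(\mu)\le0$.
Since $c\le d$, the number $\alpha(a)$ is bounded below for each $\alpha\in\Pi$.
These bounds are independent of the gallery.
By \eqref{eq:full}, $a$ lies in a fixed bounded set.
So the number of walls between $c$ and $d$ is bounded.
\end{proof}

The next proof uses folded galleries, as in \cite{GL}.

\begin{lem}\label{lem:fold}
We have $T_wy_c = 0$ for every alcove $c$ and every $w\in W_\aff$ with $\ell(w)\ge(r+1)\#W$.
\end{lem}
\begin{proof}
Let $w = s_k\dotsm s_1$ be a reduced expression.
Define alcoves $d_0 = c,d_1,\dots,d_k$ as follows.
Let $d$ be the neighbor of $d_{i-1}$ of type $s_i$.
If $d_{i-1}\to d$ is a step, put $d_i = d$.
Otherwise put $d_i = d_{i-1}$, and call $i$ a fold.
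By \eqref{eq:action}, $T_{s_i}\dotsm T_{s_1}y_c\in\kappa y_{d_i}$, and this vector is zero if $d_{i-1}\to d_i$ is a null step.
Suppose that there are fewer than $\#W$ folds.
Then there are $r$ consecutive indices without a fold, and Lemma~\ref{lem:null} finishes the proof.

It remains to count the folds.
Let $c_0 = c,c_1,\dots,c_k$ be the gallery of type $(s_1,\dots,s_k)$.
It is minimal.
Let $a$ be the vector from a point of $c_0$ to a point of $c_k$.
Let $g_i\in W_\aff$ be the element with $g_ic_i = d_i$, and let $a_i\in Wa$ be the image of $a$ under its linear part.
If $i$ is not a fold, then $g_i = g_{i-1}$ and $a_i = a_{i-1}$.

Let $i$ be a fold, so that $g_{i-1}c_i\to g_{i-1}c_{i-1}$ is a step, say of direction $\gamma$.
By minimality, its wall has $g_{i-1}c_0$ on the side of $g_{i-1}c_{i-1}$, and $g_{i-1}c_k$ on the other side.
Hence $\gamma(a_{i-1})<0$.
The element $g_i$ is $g_{i-1}$ followed by the reflection in this wall, so $a_i = a_{i-1}-\gamma(a_{i-1})\check{\gamma}$.
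Therefore $\sum_{\beta\in\Delta^+}\beta(a_i)$ increases strictly at each fold.
It takes at most $\#W$ values, so there are fewer than $\#W$ folds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
By Lemma~\ref{lem:fold}, Theorem~\ref{thm:change} applies to every $x_c$, with $\varphi$ the identity and $h = (r+1)\#W$.
Starting from $c = z^{-h-1}d$, it shows that $y_d$ is an affine weight vector for every $d$.
By Lemma~\ref{lem:step}, all the $y_d$ span the same line $\kappa y$.
By (C1) and (C3), $\mu$ satisfies the condition on steps in Lemma~\ref{lem:sign}~(2).

Let $\Psi$ be a component of $\Delta$ which does not vanish on $\mu$.
By Lemma~\ref{lem:sign}, $G_\Psi'$ acts trivially on the $G$-representation generated by $y$.
This representation contains $X(Q,\tau)$, which is irreducible.
Evaluation at $1$ shows that $B\cap Q\cap G'_\Psi$ acts trivially on $\tau$.

Let $\gamma\in\Psi\cap\Delta^+$.
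We cannot have $\gamma(\mu)>0$, because $U_\gamma$ would act non-trivially on $C_c^\infty(U^\mu)$.
Suppose that $\gamma(\mu) = 0$, and let $\Psi'\subset\Psi$ be the component of $\Delta_L$ containing $\gamma$.
The groups $U_\beta$ for $\beta\in\Psi'\cap\Delta^+$ act trivially on $\tau$.
So every affine simple reflection of $L$ belonging to $\Psi'$ fixes $y_\tau$, contrary to Lemma~\ref{lem:sign}~(1).
Hence $\gamma(\mu)<0$.

Let $\Pi_2$ be the set of simple roots in all such components $\Psi$, and put $\Pi_1 = \Pi\setminus\Pi_2$.
These two sets are orthogonal, and $Z\cap M'_{\{\alpha\}}$ acts trivially on $\tau$ for $\alpha\in\Pi_2$.
This proves \eqref{eq:goal}.
\end{proof}

\section{Restriction Theorem}\label{sec:restriction}
\subsection{Composition factors}
Let $\sigma$ be a supersingular representation of $M_{\Pi_1}$, and let $w\in W$ satisfy $w^{-1}(\Pi_1)\subset\Delta^+$.
Choose a lift $\dot{w}\in\Nor$ and put
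\[
	X_w(\sigma) = X(w^{-1}\overline{P}_{\Pi_1}w,\sigma^w),\qquad\sigma^w(g) = \sigma(\dot{w}g\dot{w}^{-1}).
\]
Each parabolic subgroup containing $Z$ is $w^{-1}\overline{P}_{\Pi_1}w$ for exactly one such pair $(\Pi_1,w)$.
By Lemma~\ref{lem:tensor} and Proposition~\ref{prop:distinct}, $X_w(\sigma)$ is irreducible, and it determines $\Pi_1$, $w$ and $\sigma$.

\begin{thm}\label{thm:main}
Let $\Lambda = (\Pi_1,\Pi_2,\sigma)\in\mathcal{P}$.
\begin{enumerate}
\item The representation $I(\Lambda)|_B$ has finite length. Its composition factors are the $X_w(\sigma)$ for $w\in W(\Lambda)$, each with multiplicity one.
\item Each $X(Q,\tau)$ is a composition factor of $I(\Lambda)|_B$ for exactly one $\Lambda\in\mathcal{P}$.
\item The socle of $I(\Lambda)|_B$ is the image of $X(\Lambda)\simeq X_{w_{\Pi_2}}(\sigma)$. No other composition factor embeds into a representation of $G$.
\end{enumerate}
\end{thm}
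\begin{proof}
(1)
Put $\Theta = \Pi_1\cup\Pi_2$.
The Bruhat decomposition gives a $B$-stable filtration of $J(\Lambda)$.
Its graded pieces are the representations $\cInd_{B\cap w^{-1}\overline{P}_\Theta w}^B\sigma^w$, where $w$ runs through representatives of $W_\Theta\backslash W$.
Since $W_\Theta = W_{\Pi_1}\times W_{\Pi_2}$, each coset has a unique representative with
\begin{equation}\label{eq:rep}
	w^{-1}(\Pi_1)\subset\Delta^+,\qquad w^{-1}(\Pi_2)\subset-\Delta^+.
\end{equation}
It is $w_{\Pi_2}w'$, where $w'$ is the shortest element of the coset.
The roots of $\overline{P}_\Theta$ which are not roots of $\overline{P}_{\Pi_1}$ are the positive roots of $\Delta_{\Pi_2}$, and $w^{-1}$ makes them negative.
So $B\cap w^{-1}\overline{P}_\Theta w = B\cap w^{-1}\overline{P}_{\Pi_1}w$, and the graded piece is $X_w(\sigma)$.

Thus $J(\Lambda)|_B$ is multiplicity free, and its factors are the $X_w(\sigma)$ with $w$ as in \eqref{eq:rep}.
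The open cell gives $X(\Lambda)\simeq X_{w_{\Pi_2}}(\sigma)$.
For $\alpha\in\Pi_\sigma\setminus\Pi_2$, the factors of $J(\Pi_1,\Pi_2\cup\{\alpha\},\sigma)$ are those with $w^{-1}(\alpha)<0$.
The factors which remain in $I(\Lambda)$ are those with $w\in W(\Lambda)$.

(2)
The representation $X(Q,\tau)$ is $X_w(\sigma)$ for a unique $(\Pi_1,w,\sigma)$, and the condition $w\in W(\Lambda)$ holds for a unique $\Pi_2\subset\Pi_\sigma$.

(3)
We have $w_{\Pi_2}\in W(\Lambda)$.
By multiplicity one, $X(\Lambda)$ maps injectively to $I(\Lambda)$.
By Theorem~\ref{thm:embed}, a composition factor which embeds into a representation of $G$ is $X(\Lambda')$ for some $\Lambda'$.
It occurs in $I(\Lambda')$, so $\Lambda' = \Lambda$ by (2).
This applies in particular to every irreducible subrepresentation of $I(\Lambda)|_B$.
\end{proof}

\subsection{Homomorphisms and corollaries}
\begin{thm}\label{thm:hom}
Let $\Lambda = (\Pi_1,\Pi_2,\sigma)\in\mathcal{P}$.
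Let $\pi$ be a representation of $G$ with no subrepresentation isomorphic to $I(\Pi_1,\Pi_2',\sigma)$ for $\Pi_2\subsetneq\Pi_2'\subset\Pi_\sigma$.
Then $\Hom_B(I(\Lambda),\pi) = \Hom_G(I(\Lambda),\pi)$.
In particular, this holds for every $\pi$ if $\Pi_2 = \Pi_\sigma$.
\end{thm}
\begin{proof}
Let $\phi\in\Hom_B(I(\Lambda),\pi)$.
By Proposition~\ref{prop:envelope}, its restriction to $X(\Lambda)$ extends to a $G$-homomorphism $J(\Lambda)\to\pi$.
By the assumption on $\pi$, this extension kills the kernel of $J(\Lambda)\to I(\Lambda)$.
So it induces $\phi'\in\Hom_G(I(\Lambda),\pi)$, and $\phi-\phi'$ factors through $I(\Lambda)/X(\Lambda)$.
By Theorem~\ref{thm:main}, this quotient has finite length and none of its composition factors embeds into $\pi$.
Hence $\phi = \phi'$.
\end{proof}

\begin{cor}\label{cor:ff}
If $\pi$ and $\pi'$ are irreducible admissible representations of $G$, then $\Hom_B(\pi,\pi') = \Hom_G(\pi,\pi')$.
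\end{cor}
\begin{proof}
If $\pi\not\simeq\pi'$, both sides are zero by Theorem~\ref{thm:main}~(2).
If $\pi\simeq\pi'$, apply Theorem~\ref{thm:hom}.
\end{proof}

\begin{cor}
Assume that $\Delta$ is irreducible.
Then $I(\Lambda)|_B$ is irreducible exactly in the following cases.
\begin{enumerate}
\item $\Pi_1 = \Pi$, that is, $I(\Lambda)$ is supersingular.
\item $\Pi_2 = \Pi_\sigma = \Pi$, that is, $I(\Lambda) = \sigma$ is trivial on $M'_\Pi$.
\item $\Pi_2 = \emptyset$ and $\Pi_\sigma = \Pi$, that is, $I(\Lambda)$ is the tensor product of the Steinberg representation with a representation as in (2).
\end{enumerate}
\end{cor}
\begin{proof}
In these cases $W(\Lambda)$ is $\{1\}$ or $\{w_\Pi\}$.
Conversely, assume that $\#W(\Lambda) = 1$.
The set $W(\Lambda)$ meets every coset in $W_{\Pi_1\cup\Pi_\sigma}\backslash W$, so $\Pi = \Pi_1\cup\Pi_\sigma$.
These two subsets are orthogonal, so one of them is $\Pi$.
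If $\Pi_\sigma = \Pi$, then $W(\Lambda)$ contains $w_{\Pi_2}$ and $w_{\Pi\setminus\Pi_2}w_\Pi$.
Comparing their lengths, we get $\Delta = \Delta_{\Pi_2}\cup\Delta_{\Pi\setminus\Pi_2}$.
Hence $\Pi_2$ is $\emptyset$ or $\Pi$.
\end{proof}

\begin{rem}
It follows that an irreducible admissible representation has finite length under every parabolic subgroup.
A supersingular representation of $\GL_n(F)$ is irreducible under the mirabolic subgroup, because the product of this subgroup with the center contains $B$.
\end{rem}

\subsection{Banach space representations}
Let $Y$ be a representation of $B$ of finite length whose composition factors all have the form $X_w(\sigma)$.
Let $\delta(Y)$ be the smallest length of an element $w\in W$ which occurs among them, and put $\delta(0) = \infty$.
This is well defined by Proposition~\ref{prop:distinct}.

\begin{lem}\label{lem:delta}
Let $\pi\ne0$ be a representation of $G$ of finite length with admissible composition factors.
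If a $B$-subrepresentation $Y$ generates $\pi$ under $G$, then $\delta(\pi/Y)>\delta(Y)$.
\end{lem}
\begin{proof}
We use induction on the length of $\pi$.
By Theorems~\ref{thm:main} and~\ref{thm:embed}, $Y$ contains a subrepresentation $Y_0\simeq X(\Lambda)$ for some $\Lambda$.
By Proposition~\ref{prop:envelope}, the $G$-representation $\pi_0$ generated by $Y_0$ is a quotient of $J(\Lambda)$, and $\pi_0/Y_0$ is a quotient of $J(\Lambda)/X(\Lambda)$.
Among the elements satisfying \eqref{eq:rep}, $w_{\Pi_2}$ is the unique shortest one.
So $\delta(\pi_0/Y_0)>\delta(Y_0)\ge\delta(Y)$.
We also have $\delta(\pi/(Y+\pi_0))>\delta(Y)$.
This is clear if $\pi_0 = \pi$, and otherwise it follows from the inductive hypothesis for $\pi/\pi_0$.
Every composition factor of $\pi/Y$ occurs in $\pi_0/Y_0$ or in $\pi/(Y+\pi_0)$.
\end{proof}

As in \cite{Pas}, let $E$ be a complete discretely valued field with residue field $\kappa$.
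Let $\mathcal{O}$ be its ring of integers and $\varpi$ a uniformizer.
A unitary Banach space representation of $G$ is an $E$-Banach space $V$ with a continuous action which preserves an open bounded lattice $V^0$.
Its reduction $V^0/\varpi V^0$ is smooth.
We say that $V$ is \emph{residually of finite length} if the reduction has finite length and admissible composition factors.

Any two open bounded lattices are commensurable.
So the finiteness of the length and the composition factors of the reduction do not depend on the stable lattice, whether we consider $G$ or $B$.
Indeed, one reduces to lattices $\varpi V^0\subset V^1\subset V^0$, and then both reductions are built from $V^0/V^1$ and $V^1/\varpi V^0$.
If $V$ is residually of finite length, we can therefore define $\delta$ for its closed $B$-stable subspaces, and for the quotients by them, as the value of $\delta$ on the reduction.

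\begin{prop}\label{prop:Banach}
Let $V$ be residually of finite length.
Let $Y\ne0$ be a closed $B$-stable subspace and $V'$ the closed $G$-stable subspace which it generates.
Then $\delta(V'/Y)>\delta(Y)$.
\end{prop}
\begin{proof}
Put $Y^0 = Y\cap V^0$, and let $\mathcal{L}$ be the closure of $\mathcal{O}[G]Y^0$.
The images of the modules $\mathcal{L}_k = \varpi^{-k}\mathcal{L}\cap V^0$ in $V^0/\varpi V^0$ form an increasing sequence of subrepresentations.
It is constant from some index $k$ on.
So $\mathcal{L}_\infty = E\mathcal{L}\cap V^0$ satisfies $\mathcal{L}_\infty = \mathcal{L}_k+\varpi\mathcal{L}_\infty$.
Since $\mathcal{L}_k$ is closed, iteration gives $\mathcal{L}_\infty = \mathcal{L}_k$.
Hence $E\mathcal{L}$ is closed, so it equals $V'$, and $\mathcal{L}$ is an open bounded lattice in $V'$.

We have $Y\cap\mathcal{L} = Y^0$.
So $Y^0/\varpi Y^0$ embeds into $\mathcal{L}/\varpi\mathcal{L}$, and the cokernel is a reduction of $V'/Y$.
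The image generates $\mathcal{L}/\varpi\mathcal{L}$ under $G$, because $\varpi\mathcal{L}$ is open in $\mathcal{L}$.
Now apply Lemma~\ref{lem:delta}.
\end{proof}

\begin{thm}\label{thm:Banach}
Let $V_1$ and $V_2$ be unitary Banach space representations of $G$ which are residually of finite length.
\begin{enumerate}
\item If $V_2$ is topologically irreducible, then every $B$-equivariant topological isomorphism $V_1\to V_2$ is $G$-equivariant.
\item If all composition factors of the reduction of $V_1$ are supersingular, then every closed $B$-stable subspace of $V_1$ is $G$-stable.
\end{enumerate}
\end{thm}
\begin{proof}
(1)
Let $Y\subset V_1\oplus V_2$ be the graph, and let $V'$ be as in Proposition~\ref{prop:Banach}.
We have $V' = Y\oplus(V'\cap V_2)$.
If $V'\ne Y$, then $V'\cap V_2 = V_2$.
So $V'/Y\simeq V_2\simeq Y$ as representations of $B$, which contradicts the proposition.
Hence $Y$ is $G$-stable.

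(2)
A supersingular representation $\sigma$ of $G$ restricts to $X_1(\sigma)$.
So, for a closed $B$-stable subspace $Y\ne0$, we have $\delta(Y) = 0$, and $\delta(V'/Y) = 0$ unless $V' = Y$.
By Proposition~\ref{prop:Banach}, $V' = Y$.
\end{proof}

\end{document}
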